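\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Gaussian asymptotics for Eulerian circuits of lattice graphs in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the Eulerian circuits of a large piece of the undirected lattice $\Z^d$, with wired boundary, according to the current they carry. For every $d\ge3$ the distribution is asymptotically Gaussian: the rescaled current of a uniformly random circuit converges to divergence-free white noise, with a coefficient depending only on $d$. We also prove that the entropy per vertex and the local limit exist.
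\end{abstract}

\section{Introduction}

An \emph{Eulerian circuit} of a connected graph $G$ with even degrees is a closed walk that traverses each edge once. We identify circuits that differ only in their starting point, and write $EC(G)$ for their number. Computing $EC(G)$ is $\#P$-complete \cite{BW}. A polynomial randomized approximation scheme was recently obtained by Chen and Liu \cite{CL}.

Asymptotic formulas come from Gaussian approximation. McKay and Robinson \cite{MR} treated complete graphs, and Isaev \cite{Is} treated graphs whose algebraic connectivity is proportional to the number of vertices. For Eulerian orientations, the method reaches expanders of polylogarithmic degree \cite{IMZ}. In these works the count is an integral whose integrand is nearly Gaussian, because the degrees are large and the graph mixes well. For bounded degrees and no mixing, it is known that the entropy of Eulerian orientations converges along locally convergent graph sequences \cite{BBC}.

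On a lattice both assumptions fail, and the question is whether Gaussian behaviour survives at large scales. A circuit directs every edge, and so defines a divergence-free vector field, its \emph{current}. Physical arguments predict that in dimension $d\ge3$ such constrained fields become Gaussian, with a renormalized coefficient. This is called a Coulomb phase \cite{HKMS}. Related predictions for loop models with crossings, where Eulerian circuits are the case of loop weight zero, are given in \cite{JRS,NSSO}. The standard rigorous routes to Gaussian behaviour use planarity \cite{Ke}, a convex interaction \cite{NS} or a small parameter \cite{DW}, and none of these is available here. See \cite{CSW} for the neighbouring problem of dimers in three dimensions.

In the present work we prove the Gaussian prediction for uniformly random Eulerian circuits in every dimension $d\ge3$. The results are stated in Section 2.

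We replace the integral by a pair of determinants attached to the random orientation. Reversing the trails of a decomposition one at a time gives an exact symmetry of these determinants (Section 3). It may be viewed as a combinatorial form of the supersymmetry used in \cite{JRS}. The determinants bound the current by the diffusivity of a random walk that follows the circuit's orientation. This diffusivity is in turn bounded by the current, and for $d\ge3$ the two inequalities close (Section 4). In the limit, the symmetry becomes the differential equation of the Gaussian law (Section 5). Sections 6--8 contain the supporting proofs. The idea of identifying a Gaussian limit by homogenization goes back to Naddaf and Spencer \cite{NS}. Other borrowed ideas are credited where they are used.

\section{Main result}

Fix $d\ge3$. For a finite set $V\subset\Z^d$ with $n=|V|$, let $E$ be the set of lattice edges with at least one end in $V$. Identify all ends outside $V$ into one vertex $o$. The resulting multigraph $G(V)$ is connected and has even degrees.

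We write $e=(x,i)$ for the edge joining $x$ and $x+\vec e_i$. Given an Eulerian circuit, put $\sigma_e=1$ if it crosses $e$ from $x$ to $x+\vec e_i$, and $\sigma_e=-1$ otherwise. For a real function $g$ on the edges, let
\[
X(g)=\sum_{e\in E}\sigma_eg_e .
\]
The symbols $\Prob$ and $\E$ refer to a uniformly random Eulerian circuit.

Let $U\subset\R^d$ be a nonempty bounded open convex set, and put $V_L=LU\cap\Z^d$ and $G_L=G(V_L)$. A continuous vector field $g:\R^d\to\R^d$ gives the edge function
\[
g^L_{(x,i)}=L^{-d/2}g_i(x/L).
\]
Let $\Pi$ be the orthogonal projection of $L^2(U;\R^d)$ onto the divergence-free fields, that is, onto the orthogonal complement of $\{\nabla\phi:\phi\in C_c^\infty(U)\}$.

\begin{Theorem}\label{main}
For every $d\ge3$ there is a constant $\kappa=\kappa(d)\in[1,\infty)$ with the following property. For all $U$ and $g$ as above, $X(g^L)$ converges as $L\to\infty$, in distribution and with all moments, to a centred Gaussian variable of variance
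\[
v=\kappa\int_U|\Pi g|^2 .
\]
In particular, if $v>0$ and $\alpha<\beta$, then the number of Eulerian circuits of $G_L$ with $\alpha\le X(g^L)\le\beta$ equals
\[
(1+o(1))\,\frac{EC(G_L)}{\sqrt{2\pi v}}\int_\alpha^\beta e^{-x^2/(2v)}\,dx .
\]
\end{Theorem}

By linearity, the convergence holds jointly for finitely many fields.

A function is \emph{local} if it depends on finitely many coordinates. Let $\theta_x$ be the shift that moves $x$ to the origin. Where necessary, $\sigma$ is extended arbitrarily outside $E$.

\begin{Theorem}\label{local}
There are a constant $s_d$ and a probability measure $\mu$ on Eulerian orientations of $\Z^d$, both independent of $U$, such that $\log EC(G_L)=(s_d+o(1))|V_L|$ and
\begin{equation}\label{LLN}
L^{-d}\sum_{x\in V_L}\zeta(x/L)F(\theta_x\sigma)\longrightarrow\mu(F)\int_U\zeta
\end{equation}
in probability, for every local $F$ and continuous $\zeta$. The measure $\mu$ is invariant under the symmetries of $\Z^d$ and ergodic under translations.
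\end{Theorem}

\begin{Theorem}\label{whole}
Let $\sigma$ have law $\mu$, and let $g$ be continuous with compact support. Then $\sum_e\sigma_eg^L_e$ converges, in distribution and with all moments, to a centred Gaussian variable of variance $\kappa\int_{\R^d}|\Pi g|^2$, where $\Pi$ is defined with $U=\R^d$.
\end{Theorem}

\begin{Remark}\label{kappa}
Let $W_d$ be the expected number of visits of simple random walk on $\Z^d$ to its starting point. We show in Section 4 that $\kappa\le d/(d+1-2W_d)$. Thus $\kappa(3)<3.11$ and $\kappa(d)=1+O(1/d)$.
\end{Remark}

\begin{Remark}
The total $EC(G_L)$ is determined here only to exponential order. We make no claim about $d=2$ or periodic boundary conditions. The law of $\sigma$ also differs from the uniform law on Eulerian orientations, since each orientation is weighted by its number of circuits.
\end{Remark}

\section{Reduction to determinants}

In this section $V$ is any finite set. A \emph{transition system} $\tau$ divides the $2d$ edges at each vertex of $V$ into pairs. Following the pairs splits $E$ into \emph{excursions}, which run from $o$ to $o$, and \emph{loops}, which are closed trails avoiding $o$. There are $k_o=\frac12\deg o$ excursions. Let $\cT(V)$ be the set of systems without loops.

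A circuit consists of a system in $\cT(V)$, a direction for each excursion, and a cyclic order of the excursions. Hence
\begin{equation}\label{EC}
EC(G(V))=2^{k_o}(k_o-1)!\,|\cT(V)| .
\end{equation}
Under $\Prob$, the system $\tau$ is uniform in $\cT(V)$. Given $\tau$, the directions of the excursions are independent and uniform.

\subsection{Three exact relations}

We use a weighted form of the BEST theorem \cite{AB}. Consider a digraph in which each vertex $x$ has in-degree and out-degree $k_x\ge1$. Write $e^-$ and $e^+$ for the tail and head of $e$. For edge weights $w_e$, put $w(F)=\prod_{e\in F}w_e$ and
\[
(\hat A_wf)(x)=\sum_{e^-=x}\big(f(x)-w_ef(e^+)\big).
\]

\begin{Lemma}\label{best}
Choose at each vertex a bijection from incoming to outgoing edges, and let $\ell$ run over the resulting closed trails. The sum of $\prod_\ell(1-w(\ell))$ over all choices equals $\det\hat A_w\,\prod_x(k_x-1)!$.
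\end{Lemma}

\begin{proof}
Expand the product, and group the terms by the edge set $F$ of the selected trails. Suppose two edges of $F$ enter the same vertex. Exchanging their successors changes the number of selected trails by one, so these terms cancel. In the remaining terms $F$ is a union of $j$ vertex-disjoint cycles, and its contribution is $(-1)^jw(F)\prod_x(k_x-1)!\prod_{x\text{ not on }F}k_x$. This is the cycle expansion of the determinant.
\end{proof}

Fix an Eulerian orientation $\sigma$ of $G(V)$. Let $A_w$ be $\hat A_w$ with the row and column of $o$ removed, and write $A$ for the case $w\equiv1$. Write $\tau\sim\sigma$ if every pair of $\tau$ has one incoming and one outgoing edge. For an excursion or loop $\gamma$, put $\xi_\gamma=\sum_{e\in\gamma}\sigma_eg_e$. Take $w_e=e^{s\sigma_eg_e}$ and define
\[
D(s)=\frac{\det A_w}{\det A},\qquad H(s)=-\frac{\det\hat A_w}{\det A_w},\qquad N_\sigma=((d-1)!)^n\det A .
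\]
With $\gamma$ running over excursions and $\ell$ over loops, we have
\begin{align}
N_\sigma D(s)&=\sum_{\tau\sim\sigma}\ \prod_\ell(1-e^{s\xi_\ell}),\label{D}\\
N_\sigma D(s)H(s)&=\sum_{\tau\sim\sigma}\ \sum_\gamma(e^{s\xi_\gamma}-1)\prod_\ell(1-e^{s\xi_\ell}).\label{DH}
\end{align}
Formula \eqref{D} is Lemma \ref{best} with weight zero on the edges leaving $o$. For \eqref{DH}, apply the lemma and sum first over the bijections at $o$. By the one-vertex case of the lemma, this gives the factor $(k_o-1)!\sum_\gamma(1-w(\gamma))$.

Putting $s=0$ in \eqref{D} shows that $N_\sigma>0$ is the number of $\tau\in\cT(V)$ with $\tau\sim\sigma$. So $\Prob(\sigma)$ is proportional to $N_\sigma$.

\begin{Proposition}\label{ward}
Let $X=X(g)$.
\begin{itemize}
\item[(a)] Both $\E[e^{yX}D(z-y)]$ and $\E[e^{yX}(DH)(z-y)]$ are even functions of $z$.
\item[(b)] $\E D''(0)\le0$.
\item[(c)] $\E[\sum_\gamma\xi_\gamma^2\mid\sigma]\le H''(0)$ for every $\sigma$.
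\end{itemize}
\end{Proposition}

\begin{proof}
Summing over $\sigma$ and $\tau\sim\sigma$ is the same as summing over all $\tau$ and over both directions of each excursion and loop. Put $s=z-y$ and multiply the summands of \eqref{D} and \eqref{DH} by $e^{yX}$. They become $\prod_\ell(e^{y\xi_\ell}-e^{z\xi_\ell})$ multiplied by
\[
\prod_\gamma e^{y\xi_\gamma}\qquad\text{and by}\qquad\sum_\gamma(e^{z\xi_\gamma}-e^{y\xi_\gamma})\prod_{\gamma'\ne\gamma}e^{y\xi_{\gamma'}},
\]
respectively. Summing over directions replaces each exponential by twice the corresponding hyperbolic cosine. This proves (a). For $y=0$, each loop contributes $2-2\cosh z\xi_\ell$, which proves (b).

For (c), let $\sum'$ denote the sum over $\tau\sim\sigma$ with exactly one loop $\ell$, divided by $N_\sigma$. Differentiating \eqref{D} and \eqref{DH} gives $H(0)=0$, $H'(0)=X$, $D'(0)=-\sum'\xi_\ell$ and
\[
H''(0)+2D'(0)X=\E\Big[\sum_\gamma\xi_\gamma^2\,\Big|\,\sigma\Big]-2{\sum}'(X-\xi_\ell)\xi_\ell .
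\]
So $H''(0)$ exceeds the conditional expectation by $2\sum'\xi_\ell^2\ge0$.
\end{proof}

\subsection{Adding a gradient}

Functions on $V$ are extended by zero. We write $\ip\cdot\cdot$ for the standard bilinear product and $\|\cdot\|$ for the $\ell^2$ norm. For $e=(x,i)$, put
\[
\nabla_ef=f(x+\vec e_i)-f(x),\qquad \bar f_e=\tfrac12\big(f(x+\vec e_i)+f(x)\big).
\]
Then $\nabla(\phi f)=\bar\phi\nabla f+\bar f\nabla\phi$. Since $\sigma$ is Eulerian, $X(\nabla f)=0$, and therefore
\begin{equation}\label{parts}
\ip{\sigma\bar\phi}{\nabla f}=-\ip{\sigma\bar f}{\nabla\phi}.
\end{equation}
Let $Q=\nabla^*\nabla$ be the Laplacian matrix of $G(V)$ with the row and column of $o$ removed. The norm dual to $\|\nabla f\|$ is $\|f\|_-=\|Q^{-1/2}f\|$. Define
\[
B(\phi,g)=-2\sum_e\phi(e^-)\sigma_eg_e=\ip{\nabla\phi}{g}-2\ip{\sigma\bar\phi}{g}.
\]
By \eqref{parts},
\begin{equation}\label{energy}
2\ip f{Af}=B(f,\nabla f)=\|\nabla f\|^2 .
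\end{equation}

Put
\[
t_g(x)=\tfrac12\sum_{e\ni x}\sigma_eg_e,\qquad b(x)=\sum_{e^-=x}\sigma_eg_e,\qquad u=A^{-1}b,\qquad h=g+\nabla u .
\]
Then $\ip{t_g}\phi=X(g\bar\phi)$, $\|t_g\|^2\le d\|g\|^2$ and $\|b\|_-\le\|t_g\|_-+\|g\|$. The choice of $u$ gives
\begin{equation}\label{harm}
\sum_{e^-=x}\sigma_eh_e=0\quad(x\in V),\qquad\text{that is,}\qquad B(\phi,h)=0\ \text{ for all }\phi .
\end{equation}
Taking $\phi=u$, we find
\begin{equation}\label{hbound}
\|h\|^2=\|g\|^2+4\ip{t_g}u-\|\nabla u\|^2\le\|g\|^2+4\|t_g\|_-^2 .
\end{equation}

Replacing $g$ by $h$ conjugates $\hat A_w$ by a diagonal matrix, so it does not change $X$, $D$ or $H$. From now on we take $w_e=e^{s\sigma_eh_e}$. Put $\alpha_e=w_e-1$ and, for $x\in V$,
\[
\beta(x)=\sum_{e^-=x}\alpha_e=\sum_{e^-=x}(\alpha_e-s\sigma_eh_e).
\]
In $\hat A_w$, add all other rows to the row of $o$ and all other columns to the column of $o$. The Schur complement formula then gives
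\begin{equation}\label{schur}
H(s)=\sum_e\alpha_e+\sum_e\alpha_e\,(A_w^{-1}\beta)(e^+).
\end{equation}
Since $\beta=O(s^2)$, for small $s$ we have expansions
\begin{equation}\label{taylor}
H(s)=Xs+\tfrac12\|h\|^2s^2+\sum_{j\ge3}H_js^j,\qquad \log D(s)=\sum_{j\ge1}c_js^j .
\end{equation}

\section{Asymptotic estimates of determinants}

The letters $C$ and $c$ denote positive constants that do not depend on $V$, $\sigma$ or $L$. For $0\le\lambda\le1$, put $\Gamma_\lambda=(A+\lambda I)^{-1}$.

\begin{Lemma}\label{green}
The entries of $e^{-tQ}$ and $e^{-tA}$ lie in $[0,C(1+t)^{-3/2}]$. Moreover:
\begin{itemize}
\item[(a)] $\|f\|_\infty\le C\|\nabla f\|$ for every $f$;
\item[(b)] every row or column $f$ of $\Gamma_\lambda$ satisfies $\|\nabla f\|\le C$;
\item[(c)] every row or column $f$ of $\Gamma_0-\Gamma_\lambda$ satisfies $0\le f\le C\lambda^{1/2}$ and $\|\nabla f\|\le C\lambda^{1/4}$.
\end{itemize}
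\end{Lemma}

\begin{proof}
The transpose of $A$ is the matrix for $-\sigma$. So $e^{-tA}$ is nonnegative, with row and column sums at most $1$. We follow Nash's argument \cite{Na}. By \eqref{energy} and the inequality $\|f\|^{2+4/d}\le C\|\nabla f\|^2\|f\|_1^{4/d}$ on $\Z^d$, a row or column $f_t$ of $e^{-tA}$ satisfies $\frac{d}{dt}\|f_t\|^2\le-c\|f_t\|^{2+4/d}$. Hence $\|f_t\|^2\le C(1+t)^{-d/2}$. The semigroup property and the Cauchy--Schwarz inequality now bound the entries. The same argument applies to $Q$.

Integrating in $t$ bounds the entries of $Q^{-1}$ and $\Gamma_\lambda$ by $C$. This gives (a) and, with \eqref{energy}, also (b). The entries of $\Gamma_0-\Gamma_\lambda=\int_0^\infty(1-e^{-\lambda t})e^{-tA}dt$ lie in $[0,C\lambda^{1/2}]$. If $f$ is a column of this matrix, then $Af$ is a column of $\lambda\Gamma_\lambda$, so $\|Af\|_1\le1$. Therefore $\|\nabla f\|^2\le2\|f\|_\infty$. Rows are handled by reversing $\sigma$.
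\end{proof}

For $T\ge0$, write the positive definite matrix $Q^{-1}e^{-TQ}$ as $\sum_j\phi_j\phi_j^{\mathsf T}$, with deterministic real vectors $\phi_j$. By Lemma \ref{green}, $\sum_j\phi_j(x)^2\le C(1+T)^{-1/2}$, and
\begin{equation}\label{split}
\|f\|_-^2\le T\|f\|^2+\sum_j|\ip f{\phi_j}|^2\le T\|f\|^2+C(1+T)^{-1/2}\|f\|_1^2 .
\end{equation}

\begin{Lemma}\label{moments}
For every integer $p\ge1$, every $T\ge1$ and every deterministic edge function $g$,
\begin{gather}
\E X(g)^{2p}+\E\|t_g\|_-^{2p}+\E\|h\|^{2p}\le C_p\|g\|^{2p},\label{mom}\\
\E\ip{t_g}{Q^{-1}e^{-TQ}t_g}\le CT^{-1/2}\|g\|^2.\label{tail}
\end{gather}
\end{Lemma}

\begin{proof}
Let $M$ be the maximum of $(\E X(g)^{2p})^{1/p}$ over $\|g\|=1$. It is finite because $V$ is finite. Let $\|g\|=1$. Minkowski's inequality gives
\begin{equation}\label{mink}
\Big\|\sum_j\ip{t_g}{\phi_j}^2\Big\|_{L^p(\Prob)}\le M\sum_j\|g\bar\phi_j\|^2\le CT^{-1/2}M .
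\end{equation}
By the convexity of $x^{2p-2}$,
\[
\xi\big[(y+\xi)^{2p-1}-(y-\xi)^{2p-1}\big]\le(2p-1)\,\xi^2\big[(y+\xi)^{2p-2}+(y-\xi)^{2p-2}\big].
\]
Apply this with $\xi=\xi_\gamma$ and $y=X-\xi_\gamma$ to average over the direction of $\gamma$, and then sum over $\gamma$. Using Proposition \ref{ward}(c) and \eqref{taylor}, we get
\[
\E X^{2p}\le(2p-1)\,\E\Big[X^{2p-2}\sum_\gamma\xi_\gamma^2\Big]\le(2p-1)\,\E\big[X^{2p-2}\|h\|^2\big].
\]
H\"older's inequality, \eqref{hbound}, \eqref{split} and \eqref{mink} now give
\[
M\le(2p-1)\big(1+4dT+CT^{-1/2}M\big).
\]
Choosing $T$ large in terms of $p$ and $d$ yields $M\le C_p$. The other claims follow from \eqref{mink}, \eqref{split} and \eqref{hbound}.
\end{proof}

For $p=1$ we may also take $T=0$. The entries of $Q^{-1}$ are at most those of the Green function of $\Z^d$, which equals $W_d/(2d)$ on the diagonal and $(W_d-1)/(2d)$ at neighbours. So $\sum_j\bar\phi_j^2\le(2W_d-1)/(4d)$ on each edge, and $M\le1+M(2W_d-1)/d$. Since $W_d\le W_3<1.517$, this and Theorem \ref{main} prove Remark \ref{kappa}.

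In the next two propositions, $g$ is a smooth vector field with compact support. The quantities $h$, $c_j$ and $H_j$ are formed from $g^L$.

\begin{Proposition}\label{small}
As $L\to\infty$, each $c_j$ with $j\ge1$ and each $H_j$ with $j\ge3$ tends to zero in every $L^p(\Prob)$, $p<\infty$, uniformly in $V$.
\end{Proposition}

\begin{Proposition}\label{homog}
There is $\kappa=\kappa(d)\in[1,\infty)$ with the following property. If $V=V_L$ and $\operatorname{div}g=0$ near the closure of $U$, then $\|h\|^2\to\kappa\int_U|g|^2$ in probability.
\end{Proposition}

These are proved in Sections 6 and 8. The second uses Theorem \ref{local}, which is proved in Section 7.

\section{Proofs of Theorem \ref{main} and Theorem \ref{whole}}

First let $g$ be as in Proposition \ref{homog}, and put $X=X(g^L)$ and $v=\kappa\int_U|g|^2$. By \eqref{mom}, every subsequence has a further subsequence along which all moments $\E X^j$ converge, say to $m_j$. Consider the formal power series $M(y)=\sum_jm_jy^j/j!$.

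By \eqref{taylor}, \eqref{mom} and Propositions \ref{small} and \ref{homog}, each Taylor coefficient of $D(s)H(s)-Xs-\frac12vs^2$ tends to zero in every $L^p$. So we may pass to the limit, coefficient by coefficient, in Proposition \ref{ward}(a). It follows that the formal series
\[
(z-y)M'(y)+\tfrac12v(z-y)^2M(y)
\]
is even in $z$. Its coefficient of $z$ must vanish, so
\[
M'(y)=vyM(y).
\]
Hence $M(y)=e^{vy^2/2}$. All moments therefore converge to the Gaussian moments, which implies convergence in distribution.

Now let $g$ be any continuous field, and let $\delta>0$. Dilate $\Pi g$ slightly about an interior point of $U$, mollify it, and cut it off away from $U$. This approximates $\Pi g$ by a field $g'$ of the kind just treated. So we can choose $g'$ and $\phi\in C_c^\infty(U)$ with $\|g-g'-\nabla\phi\|_{L^2(U)}<\delta$. For large $L$, the function $g^L-g'^L$ is within $\delta$ in $\ell^2(E)$ of the discrete gradient of $L^{1-d/2}\phi(\cdot/L)$. Since $X$ vanishes on gradients, \eqref{mom} gives $\E(X(g^L)-X(g'^L))^{2p}\le C_p\delta^{2p}$. Letting $\delta\to0$ proves Theorem \ref{main}.

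For Theorem \ref{whole}, put $U=\R^d$. Let $V_L$ be a large cube, translated uniformly at random subject to containing the ball of radius $L^2$ about the origin. By Theorem \ref{local}, the cube can be taken so large that the law of $\sigma$ on this ball is within $e^{-L}$ of $\mu$ in total variation. Since $|X(g^L)|=O(L^{d/2})$, its moments under the two laws differ by $o(1)$.

Proposition \ref{ward}, Lemma \ref{moments} and Proposition \ref{small} remain valid after averaging over the translation. By the mean ergodic theorem, \eqref{LLN} holds for compactly supported $\zeta$, so the proof of Proposition \ref{homog} in Section 8 applies too. Smooth compactly supported divergence-free fields are dense in the range of $\Pi$. The argument above now proves Theorem \ref{whole}. \qed

\section{Proof of Proposition \ref{small}}

Put $\rho=\rho_0/(1+\|h\|)$, where $\rho_0\in(0,1)$ is a small constant, and let $s$ be complex with $|s|\le\rho$. By \eqref{mom}, all moments of $1/\rho$ are bounded. Define linear functionals $m_e$ by
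\[
h_em_e(f)=\alpha_e\sigma_e\nabla_ef+(\alpha_e-s\sigma_eh_e)f(e^-),
\]
with $m_e=0$ if $h_e=0$. By \eqref{harm},
\begin{equation}\label{factor}
\ip\phi{(A-A_w)f}=\sum_e\phi(e^-)h_em_e(f),\qquad\sum_e\alpha_ef(e^+)=\sum_eh_em_e(f).
\end{equation}
We have $|m_e(f)|\le2\rho|\nabla_ef|+\rho^2|h_e|\,\|f\|_\infty$, so Lemma \ref{green}(a) gives
\begin{equation}\label{mbound}
\Big(\sum_e|m_e(f)|^2\Big)^{1/2}\le C\rho\|\nabla f\| .
\end{equation}

\subsection{The coefficients $c_j$ for $j\ge2$}

Let $D_\lambda(s)=\det(A_w+\lambda I)/\det(A+\lambda I)$. By \eqref{factor}, $D_\lambda=\det(I-K_\lambda)$, where $K_\lambda$ is the $E\times E$ matrix
\[
K_\lambda(e,e')=m_e\big(\Gamma_\lambda(\cdot,e'^-)\big)\,h_{e'} .
\]
Here entries of $\Gamma_\lambda$ involving $o$ are zero. For small $\rho_0$, Lemma \ref{green} and \eqref{mbound} bound the Hilbert--Schmidt norms:
\[
\|K_\lambda\|_{HS}\le\tfrac12,\qquad\|K_0-K_\lambda\|_{HS}\le C\lambda^{1/4}.
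\]
Hence $|\tr K_0^k-\tr K_\lambda^k|\le Ck2^{-k}\lambda^{1/4}$ for $k\ge2$. Also,
\[
\tr(K_0-K_\lambda)=\sum_e\alpha_e(\Gamma_0-\Gamma_\lambda)(e^+,e^-)
\]
differs from a linear function of $s$ by at most $C\lambda^{1/2}$. Since $\log D_\lambda=-\sum_k\tr K_\lambda^k/k$, Cauchy's estimate gives
\begin{equation}\label{cauchy}
\big|c_j-[s^j]\log D_\lambda\big|\le C\lambda^{1/4}\rho^{-j}\qquad(j\ge2).
\end{equation}

For $\lambda>0$ and $s$ near zero, we also have
\[
\log D_\lambda(s)=-\sum_{k\ge1}\frac1{k(d+\lambda)^k}\sum_\omega(e^{s\xi_\omega}-1).
\]
Here $\omega$ runs over rooted closed directed walks of length $k$ in $V$, and $\xi_\omega$ is the sum of $\sigma_eg^L_e$ along $\omega$. A constant field sums to zero along a closed walk, so $|\xi_\omega|\le Ck^2L^{-1-d/2}$. At most $CkL^dd^k$ of these walks meet the support of $g^L$. Therefore $|[s^j]\log D_\lambda|\le C_{\lambda,j}L^{-2}$ for $j\ge2$. Letting $L\to\infty$ and then $\lambda\to0$ in \eqref{cauchy} proves the claim.

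\subsection{The coefficient $c_1$}

Write $D(s)=e^{c_1s}(1+\sum_{j\ge2}a_js^j)$. We have just shown that each $a_j$ tends to zero in every $L^p$. Proposition \ref{ward}(b) gives $\E c_1^2\le-2\E a_2\to0$. It remains to bound the higher moments of $c_1$.

Proposition \ref{ward}(a) with $z=\pm y$ gives $\E e^{yX}=\E[e^{yX}D(-2y)]$. Put $Y=X-2c_1$ and compare the coefficients of $y^{2p}$. By H\"older's inequality,
\[
\E Y^{2p}\le\E X^{2p}+C_p\sum_{j=2}^{2p}\E\big[|a_j|\,|Y|^{2p-j}\big]\le C_p+o(1)(1+\E Y^{2p}).
\]
So $Y$ and $c_1$ are bounded in every $L^p$. By interpolation, $c_1\to0$ in every $L^p$.

\subsection{The coefficients $H_j$}

By \eqref{factor}, \eqref{mbound} and Lemma \ref{green}(a), for small $\rho_0$ we have
\[
|\ip\phi{(A-A_w)f}|\le\tfrac14\|\nabla\phi\|\,\|\nabla f\| .
\]
Together with \eqref{energy}, this gives $\|\nabla A_w^{-1}\beta\|\le4\|\beta\|_-$. By \eqref{factor} and \eqref{mbound} again, the second sum in \eqref{schur} has modulus at most $C\|\beta\|_-$. The first sum differs from $Xs+\frac12\|h\|^2s^2$ by at most $\|h\|_\infty$.

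We have $\|\beta\|_1\le1$ and $\|\beta\|_\infty\le d\|h\|_\infty^2$. So \eqref{split} and Cauchy's estimate give, for every $T\ge1$,
\[
|H_j|\le C\rho^{-j}\big(T^{1/2}\|h\|_\infty+T^{-1/4}\big).
\]
It thus suffices to show that $\|h\|_\infty\to0$ in every $L^p$. Write $u=\Gamma_\lambda b+(\Gamma_0-\Gamma_\lambda)b$. By Lemma \ref{green}(c),
\[
\|h\|_\infty\le\|g^L\|_\infty+2\|u\|_\infty\le C\lambda^{-1}L^{-d/2}+C\lambda^{1/4}\|b\|_- .
\]
All moments of $\|b\|_-$ are bounded, by \eqref{mom}. Let $L\to\infty$ and then $\lambda\to0$. \qed

\section{Proof of Theorem \ref{local}}

Call a local function $F$ of $\tau$ or of $\sigma$ \emph{regular} if there is a number $\mu(F)$, independent of $U$, such that
\begin{equation}\label{regular}
\lim_{R\to\infty}\limsup_{L\to\infty}\frac1{|V_L|}\sum_{x\in V_L}\E\Big|R^{-d}\sum_{y\in x+\{1,\dots,R\}^d}F\circ\theta_y-\mu(F)\Big|=0 .
\end{equation}
We prove regularity first for functions of $\tau$ and then for functions of $\sigma$.

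\subsection{Concentration}

The next proof uses the flip--repair moves and switching networks of Anari \cite{An}, with an exact shuffle as in \cite{AH}. The variance bound is obtained by the Bochner method; compare \cite{BCDP,CL}.

\begin{Lemma}\label{conc}
Let $F$ be a local function of $\tau$, and let $S$ be the sum of those translates of $F$ that depend only on vertices of $V$. There are $C,s_0>0$, depending only on $d$ and $F$, such that $\E e^{s(S-\E S)}\le e^{Cs^2|V|}$ for $|s|\le s_0$.
\end{Lemma}

\begin{proof}
\emph{Encoding by bits.} Let $\omega_j\in\{0,1\}$ be independent, with $\omega_j=1$ having probability $1/(j+1)$. The permutation $(1\ q)^{\omega_1}\cdots(q-1\ q)^{\omega_{q-1}}$ sends $q$ to a uniform element. By induction, a uniform permutation of $2d$ symbols is a product of fixed transpositions, each included independently with a probability in $[1/(2d),1/2]$.

At each vertex, continue the $2d$ edges as wires through the corresponding sequence of switches, and join their far ends by a fixed pairing. This represents a uniform transition system by a vector $\omega$ of independent bits, with law $\pi$. Flipping bit $i$ gives a vector $\omega^i$ in which the two strands at switch $i$ are reconnected. Let $\Omega_j$ be the set of vectors with $j$ loops. Let $N(\omega)$ be the set of flips that reduce the number of loops. Such a flip joins a loop to another loop or to an excursion. We need three facts.

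\begin{itemize}
\item[(i)] Let $\omega'\in\Omega_0$ and $\omega\notin\Omega_0$. Then $N(\omega)$ contains a bit at which $\omega$ and $\omega'$ differ. Otherwise the wires of a loop of $\omega$ would remain separated from $o$ in $\omega'$.
\item[(ii)] If $\omega\in\Omega_0$ and $\omega^i,\omega^j\in\Omega_1$ with $i\ne j$, then $\omega^{ij}\notin\Omega_1$. Indeed, direct the excursions of $\omega$. Each of the two flips acts within one excursion and respects its direction. After flip $i$, flip $j$ therefore either merges the new loop back or splits off a second loop.
\item[(iii)] For $\omega\in\Omega_2$, divide $N(\omega)$ into three classes: flips joining the two loops, flips joining the first loop to an excursion, and flips joining the second loop to an excursion. Then $\omega^{ij}\in\Omega_0$ exactly when $i$ and $j$ lie in two different classes.
\end{itemize}

\emph{A spectral gap.} Put $W=\pi e^{sS}$, $r_i(\omega)=(W(\omega^i)/W(\omega))^{1/2}$ and $\partial_i\phi(\omega)=\phi(\omega^i)-\phi(\omega)$. For $|s|\le1$ we have $c\le r_i\le C$. Let $\cE(\phi)$ be the sum of $Wr_i(\partial_i\phi)^2$ over the unordered pairs $\{\omega,\omega^i\}$ that meet $\Omega_0$. Minimize $\cE(\phi)$ subject to $\sum_{\Omega_0}W\phi=0$ and $\sum_{\Omega_0}W\phi^2=1$, and call the minimum $\lambda$. By (i), these pairs connect all of $\Omega_0$, so $\lambda>0$.

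For a minimizer $\phi$, put $y_i=r_i\partial_i\phi$ and $y_J=\sum_{i\in J}y_i$. Then $\sum_iy_i=-\lambda\phi$ on $\Omega_0$, and $y_N=0$ on $\Omega_1$. Define $\phi$ on $\Omega_2$ by requiring $y_N=0$ there as well. It follows that
\begin{equation}\label{bochner}
\lambda^2\ge\sum_{\Omega_0}W\Big(\sum_iy_i\Big)^2+\sum_{\Omega_1}W\big(y_N^2+2y_Ny_{N^c}\big)+\sum_{\Omega_2}W\Big(y_N^2-\sum_Jy_J^2\Big),
\end{equation}
where $J$ runs over the three classes in (iii).

Expand the right side. The terms $Wy_i^2$ add up to at least $c\,\cE(\phi)=c\lambda$. By (ii) and (iii), the term $2Wy_iy_j$ occurs at $\omega$ exactly when the square $\{\omega,\omega^i,\omega^j,\omega^{ij}\}$ meets $\Omega_0$. So each such square contributes at all four corners. The sum of $\partial_i\phi\,\partial_j\phi$ over the four corners is $(\partial_i\partial_j\phi)^2$.

If $\partial_i\partial_jS=0$, the four weights $Wr_ir_j$ are equal, and the contribution of the square is nonnegative. For each $i$, this covers all but at most $C$ values of $j$. For the other squares, the weights agree up to factors $1+O(|s|)$. Choose a corner $\omega_0\in\Omega_0$. The differences of $\phi$ along the sides are at most $|\partial_i\partial_j\phi|+|\partial_i\phi(\omega_0)|+|\partial_j\phi(\omega_0)|$ in absolute value. So, for small $s$, the square contributes at least
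\[
-C|s|\,W(\omega_0)\big(\partial_i\phi(\omega_0)^2+\partial_j\phi(\omega_0)^2\big).
\]
Thus \eqref{bochner} gives $\lambda^2\ge(c-C|s|)\lambda$, and $\lambda\ge c/2$ for $|s|\le s_0$.

Finally, $\cE(S)\le C|V|\sum_{\Omega_0}W$. So the variance of $S$, under the probability on $\Omega_0$ proportional to $W$, is at most $C|V|$. This variance is the second derivative of $\log\E e^{sS}$.
\end{proof}

\subsection{Entropy and functions of $\tau$}

Fix a large $m$ and let $L\to\infty$, with $n=|V_L|$. Divide $V_L$ into blocks: cubes $\Lambda$ of side $m$, and $o(n)$ leftover single vertices. Let $\cT'\supset\cT(V_L)$ be the set of transition systems with no loop contained in one block. It is the product of the sets $\cT(\cdot)$ over the blocks.

Each loop of a system in $\cT'$ uses an edge between two blocks, so there are at most $Cn/m$ loops. At an extreme vertex of a loop there is a pair not belonging to that loop. A change at this vertex reduces the number of loops by one. So every system in $\cT'$ differs from some system in $\cT(V_L)$ at no more than $Cn/m$ vertices, and
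\begin{equation}\label{blocks}
|\cT(V_L)|\le|\cT'|\le|\cT(V_L)|\,e^{Cn(\log m)/m}.
\end{equation}
Hence all limit points of $n^{-1}\log|\cT(V_L)|$ are within $C(\log m)/m$ of $m^{-d}\log|\cT(\Lambda)|$. Since $m$ is arbitrary, the limit $s_d$ exists and does not depend on $U$. The claim about $EC(G_L)$ follows from \eqref{EC}, because $k_o=O(L^{d-1})$.

Let $F$ be a local function of $\tau$. Let $S_\Lambda$ be the sum in Lemma \ref{conc} for the cube $\Lambda$, and let $m^d\mu_m$ be its mean over $\cT(\Lambda)$. Put $\Delta=\sum_\Lambda|S_\Lambda-m^d\mu_m|$. The blocks are independent under the uniform measure on $\cT'$. By Jensen's inequality, \eqref{blocks} and Lemma \ref{conc},
\[
s\,\E\Delta\le\log\E e^{s\Delta}\le Cn\frac{\log m}m+\frac n{m^d}\big(\log2+Cs^2m^d\big).
\]
Taking $s=((\log m)/m)^{1/2}$ gives $\E\Delta\le Csn$. So all limit points of the mean spatial average of $F$ are within $Cs$ of $\mu_m$, and $\mu_m$ converges to some $\mu(F)$. A cube of side $R$ inside $V_L$ is a union of blocks, up to a fraction $O(m/R)$ of its vertices. Therefore $F$ is regular.

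\subsection{Long returns}

The relative direction of two nearby edges is fixed whenever they lie on the same excursion, even if the connection between them is very long. We show that long connections are rare. In this subsection, a family of events depending on $x$ and $R$ is \emph{negligible} if its probability, averaged over $x\in V_L$, tends to zero when first $L\to\infty$ (in the sense of the upper limit) and then $R\to\infty$.

Given $\sigma$, consider the walk that follows a uniformly chosen outgoing edge until it reaches $o$. By Lemma \ref{green}, there are constants $\varepsilon_K\to0$ with the following property: from any start, the walk visits a given vertex of $V$ at or after step $K$ with probability at most $\varepsilon_K$.

We use two classical facts about spanning forests directed towards a root set $O\cup\{o\}$, where $O\subset V$. Their number is the principal minor of $A$ indexed by $V\setminus O$ \cite{Tu}, which equals $\det A\cdot\det(\Gamma_0|_{O\times O})$. In a uniformly random such forest, the path from a vertex has the law of the loop erasure of the walk stopped at the roots \cite{Wi}.

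Given $\sigma$, let $\cF$ be a uniformly random spanning tree directed towards $o$. The \emph{past} of $x$ is the set of vertices whose path in $\cF$ passes through $x$. The next argument adapts ideas used for undirected spanning forests in \cite{BLPS,Hu}.

\begin{Lemma}\label{past}
The event that the past of $x$ has at least $R$ vertices is negligible.
\end{Lemma}

\begin{proof}
Suppose not. View $(\sigma,\cF)$ from a uniform vertex of $V_L$. Along a suitable subsequence we obtain a translation invariant limit on $\Z^d$ in which the set $Z$ of vertices with infinite past has positive density. Each vertex of $Z$ has its successor in $Z$ and at least one predecessor in $Z$. By translation invariance, the mean number of such predecessors is one. So almost surely there is exactly one, and $Z$ is a disjoint union of two-sided infinite paths. Call them \emph{trunks}.

We claim that almost surely no directed path of $\sigma$ leads from one trunk to another. Otherwise there is a fixed simple path $x_0,\dots,x_k$ which does so with positive probability, with no interior vertex in $Z$. Redirect the edges of $\cF$ at $x_0,\dots,x_{k-1}$ along this path.

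In a finite graph, this operation is at most $d^k$-to-one. It gives a spanning tree provided that the $\cF$-path from $x_k$ avoids $x_0,\dots,x_{k-1}$. This condition is decided by the first $K$ steps, up to probability $k\varepsilon_K$. So in the limit too, the operation maps the law restricted to this condition to a measure bounded by $d^k$ times the original law. On our event the condition holds, and the operation gives $x_k$ two predecessors with infinite past. This has probability zero, which proves the claim.

Since in-degrees and out-degrees equal $d$, the configuration seen from the walk is a stationary process. By Poincar\'e recurrence, a walk started in $Z$ returns to $Z$ infinitely often. So every vertex reachable from a trunk can reach $Z$, and by the claim it reaches the same trunk. The reversed walk gives the converse. The set of vertices reachable from a trunk is therefore closed under both outgoing and incoming edges, so it is all of $\Z^d$. By the claim, there is at most one trunk.

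Hence, if $y,y'\in Z$, one of them lies on the $\cF$-path from the other. This has probability at most $2\varepsilon_{\|y-y'\|_1}$. So the second moment of the fraction of a large cube occupied by $Z$ tends to zero, contradicting positive density.
\end{proof}

\begin{Lemma}\label{return}
Fix two distinct lattice edges, and let $e,e'$ be their translates by $x$. The event that one excursion traverses $e$ and, more than $R$ steps later, $e'$ is negligible.
\end{Lemma}

\begin{proof}
We may assume that both edges have their ends in $V_L$. Fix $\sigma$. Replace $e$ by the two edges $e^-\to o$ and $o\to e^+$, and do the same with $e'$. A system $\tau$ in our event still has no loops, and the stretch from $e$ to $e'$ becomes an excursion $\gamma$.

Traverse the excursions in a fixed order of their first edges, with $o\to e^+$ last. Record the last exit from each vertex of $V_L$. By the BEST bijection \cite{AB}, these exits form a spanning tree directed towards $o$, and each tree arises from $((d-1)!)^n$ systems. Since $\gamma$ is last, the tree path from each of its vertices ends with the new edge $e'^-\to o$.

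Delete the new edges from this tree. We get a forest of the original digraph with roots $O\cup\{o\}$, where $O\subset\{e^-,e'^-\}$, in which the trees rooted in $O$ contain at least $R/d$ vertices. Call such a forest \emph{large}. The conditional probability of our event is at most $C/\det A$ times the number of large forests.

Fix $O$ and $K$. There are at most $C\det A$ forests with roots $O\cup\{o\}$. Average over the position of the walk after $K$ steps. This gives, for each $z\in O$, a simple directed path of length at most $K$ from $z$ to a vertex $z'$ (possibly $o$) from which the walk hits $O$ with probability at most $2\varepsilon_K$. So all but $C\varepsilon_K\det A$ of the forests have every $z'$ in the tree of $o$.

In such a forest, redirect edges along the path from a root $z$ until it first meets the tree of $o$. Repeat for the other root if one remains. This operation is at most $C_K$-to-one and produces a spanning tree directed towards $o$. If the forest was large, then one of the at most $2K$ redirected vertices has a past of size at least $R/(2Kd)$.

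So the probability of our event is at most $C\varepsilon_K$, plus $C_K$ times the probability that some vertex within distance $K$ of $e$ or $e'$ has such a past. Apply Lemma \ref{past} and let $K\to\infty$.
\end{proof}

\subsection{Functions of $\sigma$}

Let $F$ be a local function of $\sigma$. Then $\E[F\circ\theta_x\mid\tau]$ is determined by which of the relevant edges share an excursion, and by their relative directions. Let $F_K$ be the local function of $\tau$ computed in the same way, using only connections of at most $K$ steps. By Lemma \ref{return},
\[
\lim_{K\to\infty}\limsup_{L\to\infty}\frac1n\sum_{x\in V_L}\E\big|\E[F\circ\theta_x\mid\tau]-F_K\circ\theta_x\big|=0 .
\]
Each $F_K$ is regular, and it follows that the numbers $\mu(F_K)$ converge. Call the limit $\mu(F)$.

It remains to control the fluctuations given $\tau$. Let $\Lambda$ be a cube of side $R$ away from the boundary. Let $E'$ be the set of $O(R^d)$ edges on which $\sum_{y\in\Lambda}F\circ\theta_y$ depends. Reversing an excursion $\gamma$ changes this sum by at most $C|\gamma\cap E'|$. So its variance given $\tau$ is at most $C\sum_\gamma|\gamma\cap E'|^2$.

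For each fixed $\sigma$, apply Proposition \ref{ward}(c) with $g=\sigma\mathbf 1_{E'}$. By \eqref{hbound} and \eqref{split}, for every $T\ge1$,
\[
\E\sum_\gamma|\gamma\cap E'|^2\le CTR^d+CT^{-1/2}R^{2d}.
\]
With $T=R$ this is $o(R^{2d})$. Hence $F$ is regular.

The numbers $\mu(F)$ are limits of spatially averaged expectations. So they define a translation invariant probability measure on Eulerian orientations. Choosing a symmetric $U$ shows that it is invariant under all lattice symmetries. By \eqref{regular}, averages of $F$ over large cubes converge to $\mu(F)$ in $L^1(\mu)$, so $\mu$ is ergodic. Finally, \eqref{regular} and the uniform continuity of $\zeta$ give \eqref{LLN}. \qed

\section{Proof of Proposition \ref{homog}}

We use two properties of $V_L$. The first is \eqref{LLN}. The second is that only $O(L^{d-1})$ vertices near the support of $g^L$ lie within a bounded distance of the boundary. Both also hold for the random cubes of Section 5.

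\subsection{Stationary fields}

Identify a local function $f$ with the stationary function $x\mapsto f(\theta_x\sigma)$. Let $\cH$ be the Hilbert space of stationary edge fields $J$ with norm $\|J\|_\cH^2=\sum_i\mu(J_{(0,i)}^2)$. A \emph{curl} of $f$ is a field with component $\nabla_j^*f$ in direction $i$, component $-\nabla_i^*f$ in direction $j\ne i$, and no others. Here $\nabla_i$ is the difference operator in direction $i$.

Let $\cH_{\rm pot}$ and $\cH_{\rm sol}$ be the closed spans of the gradients and of the curls of local functions. There is an orthogonal decomposition
\[
\cH=\R^d\oplus\cH_{\rm pot}\oplus\cH_{\rm sol}.
\]
Indeed, the components of a field orthogonal to all gradients and curls are annihilated by $\sum_j\nabla_j^*\nabla_j$. So they are shift invariant, and hence constant by ergodicity.

The next lemma is a form of the uniqueness of correctors in a divergence-free environment, due to Oelschl\"ager \cite{Oe} and to Kozma and T\'oth \cite{KT}. We give a proof of the form we need.

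\begin{Lemma}\label{dense}
The projections onto $\cH_{\rm pot}$ of the fields $\nabla f+2\sigma\bar f$, with $f$ local, are dense in $\cH_{\rm pot}$.
\end{Lemma}

\begin{proof}
Suppose that $\chi\in\cH_{\rm pot}$ has norm $1$ and is orthogonal to all these fields. Write $\chi=\nabla a$ for a random function $a$ on $\Z^d$, not necessarily stationary. Orthogonality means that almost surely
\begin{equation}\label{cocycle}
\sum_{e^+=x}\big(a(e^-)-a(x)\big)=0\qquad\text{for all }x.
\end{equation}

Let $\Lambda=[-2R,2R]^d\cap\Z^d$, and let $a_\Lambda$ be the average of $a$ over $\Lambda$. Approximate $\chi$ by the gradient of a local function, and apply the Poincar\'e inequality on $\Lambda$ to the remainder. This shows that
\begin{equation}\label{sublinear}
\mu\Big(\sum_{x\in\Lambda}(a(x)-a_\Lambda)^2\Big)=o(R^{d+2}).
\end{equation}

Fix $\delta>0$. Let $\Phi$ be the convex $C^1$ function that equals $y^2/2$ for $|y|\le\delta R$ and is affine on each remaining half-line. Put $\psi=\Phi(a-a_\Lambda)$, so that $|\nabla\psi|\le\delta R|\chi|$. Call an edge \emph{good} if $|a-a_\Lambda|\le\delta R$ at both ends. Take $0\le\eta\le1$ supported in $[-R,R]^d$, equal to $1$ on $[-R/2,R/2]^d$, with $|\nabla\eta|\le C/R$. By convexity, \eqref{cocycle} and \eqref{parts},
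\begin{equation}\label{cacc}
\frac12\sum_{e\text{ good}}\eta(e^+)\chi_e^2\le\sum_e\eta(e^+)\big(\psi(e^-)-\psi(e^+)\big)=-\frac12\ip{\nabla\eta}{\nabla\psi}+\ip{\sigma\bar\psi}{\nabla\eta}.
\end{equation}
By \eqref{sublinear}, the expected fraction of edges in $\Lambda$ that are not good tends to zero. The variables $\chi_e^2$ are uniformly integrable. So for large $R$ the left side has mean at least $cR^d$, with $c$ independent of $\delta$.

The first term on the right has mean at most $C\delta R^d$. In the second term, since $\ip\sigma{\nabla\eta}=0$, we may replace $\psi$ by $\psi'=\eta'(\psi-\psi_\Lambda)$. Here $\eta'$ is a cutoff supported in the interior of $\Lambda$, equal to $1$ on $[-R-1,R+1]^d$, with $|\nabla\eta'|\le C/R$. The Poincar\'e inequality gives $\mu(\|\nabla\psi'\|^2)\le C\delta^2R^{d+2}$.

The bound $\E X(g)^2\le C\|g\|^2$ passes to $\mu$ for finitely supported $g$. So \eqref{split}, with $V=\Lambda$ and $T=0$, gives $\mu(\|t_{\nabla\eta}\|_-^2)\le C\|\nabla\eta\|^2\le CR^{d-2}$. The second term equals $\ip{t_{\nabla\eta}}{\psi'}$, so its mean is also at most $C\delta R^d$. For small $\delta$ this contradicts \eqref{cacc}.
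\end{proof}

\subsection{An approximate solution}

Fix $\delta\in(0,1)$ and an integer $T\ge\delta^{-4}$. Put $P=I-Q/(4d)$ and $t=t_{g^L}$. Then
\begin{equation}\label{tsplit}
t=Qq+P^Tt,\qquad q=\frac1{4d}\sum_{j<T}P^jt,\qquad\E\|P^Tt\|_-^2\le C\delta^2\|g^L\|^2 .
\end{equation}
The last bound follows from \eqref{tail}, since the commuting matrices $P$ and $e^{-Q/(4d)}$ satisfy $0\le P\le e^{-Q/(4d)}$ as quadratic forms.

For a constant field $\xi\in\R^d$, the same formula for $q$, applied to $t_\xi$ on all of $\Z^d$, defines a local function $q_\xi$. By Lemma \ref{dense}, there are local functions $f_\xi$, linear in $\xi$, such that the $\cH_{\rm pot}$ component of
\[
J_\xi=\xi+\nabla f_\xi+2\sigma\bar f_\xi-2\nabla q_\xi
\]
has norm at most $\delta|\xi|$. By averaging, we may assume that $\xi\mapsto f_\xi$ commutes with the lattice symmetries fixing the origin. Then the mean of $J_\xi$ equals $\nu\xi$ for a scalar $\nu$, and
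\[
\|\xi+\nabla f_\xi\|_\cH^2=\kappa_\delta|\xi|^2
\]
for some $\kappa_\delta\ge1$. These choices do not depend on $U$ or $g$. We can write, linearly in $\xi$,
\[
J_\xi=\nu\xi+J'_\xi+J''_\xi ,
\]
where $J'_\xi$ is a finite sum of curls of local functions, and $J''_\xi$ is local with $\|J''_\xi\|_\cH\le C\delta|\xi|$.

For any such local family $F_\xi$, define $F^L(x)=L^{-d/2}F_{g(x/L)}(\theta_x\sigma)$, restricted to $V_L$ or to $E$. Write $\approx$ for equality up to a term whose $\ell^2$ norm tends to zero uniformly in $\sigma$. Difference operators commute with $F\mapsto F^L$ up to $\approx$. Indeed, the error is $O(L^{-1-d/2})$ at $O(L^d)$ interior points and $O(L^{-d/2})$ at $O(L^{d-1})$ boundary points. In particular $q\approx q^L$.

Put $h'=g^L+\nabla f^L$. By \eqref{parts} and \eqref{tsplit},
\[
B(\phi,h')=\ip{\nabla\phi}{\,h'+2\sigma\overline{f^L}-2\nabla q\,}-2\ip{P^Tt}{\phi},
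\]
and
\[
h'+2\sigma\overline{f^L}-2\nabla q\approx\nu g^L+J'^L+J''^L .
\]
We estimate the three terms on the right in turn.

The discrete divergence of $g^L$ on $V_L$ has norm $O(L^{-2})$ and is supported on $O(L^d)$ vertices. By the Sobolev inequality $\|\phi\|_{2d/(d-2)}\le C\|\nabla\phi\|$, the $\ell^2$ norm of $\phi$ on these vertices is at most $CL\|\nabla\phi\|$. So $\ip{\nabla\phi}{g^L}=o(1)\|\nabla\phi\|$.

The field $J'^L$ is, up to $\approx$, the restriction to $E$ of a sum of exact curls. These are orthogonal to $\nabla\phi$.

Finally, \eqref{LLN} gives, in probability and in mean,
\[
\|J''^L\|^2\to\int_U\|J''_{g(x)}\|_\cH^2\,dx\le C\delta^2\int_U|g|^2,\qquad\|h'\|^2\to\kappa_\delta\int_U|g|^2 .
\]

Now take $\phi=u-f^L$, so that $\nabla\phi=h-h'$. By \eqref{energy} and \eqref{harm}, $\|h-h'\|^2=-B(\phi,h')$. The estimates above therefore give
\[
\limsup_{L\to\infty}\E\Big|\,\|h\|-\sqrt{\kappa_\delta}\,\|g\|_{L^2(U)}\Big|\le C\delta\|g\|_{L^2(U)},
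\]
where $C$ depends only on $d$. Since $h$ does not depend on $\delta$, it follows that $|\sqrt{\kappa_\delta}-\sqrt{\kappa_{\delta'}}|\le C(\delta+\delta')$. So $\kappa_\delta$ converges as $\delta\to0$ to some $\kappa\in[1,\infty)$, and $\|h\|^2\to\kappa\int_U|g|^2$ in probability. \qed

\begin{thebibliography}{99}
\small

\bibitem{AB} T. van Aardenne-Ehrenfest, N.G. de Bruijn, Circuits and trees in oriented linear graphs, Simon Stevin 28 (1951).

\bibitem{An} N. Anari, Sampling directed Eulerian tours in $\widetilde O(m^{3/2})$ time, arXiv:2605.29566.

\bibitem{AH} O. Angel, A.E. Holroyd, Perfect shuffling by lazy swaps, Electron. Commun. Probab. 23 (2018).

\bibitem{BBC} F. Bencs, M. Borb\'enyi, P. Csikv\'ari, Number of Eulerian orientations for Benjamini--Schramm convergent graph sequences, arXiv:2409.18012.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Uniform spanning forests, Ann. Probab. 29 (2001).

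\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, J. Funct. Anal. 232 (2006).

\bibitem{BW} G. Brightwell, P. Winkler, Counting Eulerian circuits is $\#$P-complete, Proc. ALENEX/ANALCO (2005).

\bibitem{CSW} N. Chandgotia, S. Sheffield, C. Wolfram, Large deviations for the 3D dimer model, arXiv:2304.08468.

\bibitem{CL} X. Chen, K. Liu, An FPRAS for counting common bases of two matroids, arXiv:2610.06724.

\bibitem{DW} P. Dario, W. Wu, Massless phases for the Villain model in $d\ge3$, Ast\'erisque 447 (2024).

\bibitem{HKMS} D.A. Huse, W. Krauth, R. Moessner, S.L. Sondhi, Coulomb and liquid dimer models in three dimensions, Phys. Rev. Lett. 91 (2003).

\bibitem{Hu} T. Hutchcroft, Wired cycle-breaking dynamics for uniform spanning forests, Ann. Probab. 44 (2016).

\bibitem{Is} M.I. Isaev, Asymptotic enumeration of Eulerian circuits for graphs with strong mixing properties, arXiv preprint, October 2012.

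\bibitem{IMZ} M. Isaev, B.D. McKay, R.-R. Zhang, Cumulant expansion for counting Eulerian orientations, arXiv:2309.15473.

\bibitem{JRS} J.L. Jacobsen, N. Read, H. Saleur, Dense loops, supersymmetry, and Goldstone phases in two dimensions, Phys. Rev. Lett. 90 (2003).

\bibitem{Ke} R. Kenyon, Dominos and the Gaussian free field, Ann. Probab. 29 (2001).

\bibitem{KT} G. Kozma, B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices, Ann. Probab. 45 (2017).

\bibitem{MR} B.D. McKay, R.W. Robinson, Asymptotic enumeration of Eulerian circuits in the complete graph, Combin. Probab. Comput. 7 (1998).

\bibitem{NS} A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997).

\bibitem{NSSO} A. Nahum, P. Serna, A.M. Somoza, M. Ortu\~no, Loop models with crossings, arXiv:1303.2342.

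\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).

\bibitem{Oe} K. Oelschl\"ager, Homogenization of a diffusion process in a divergence-free random field, Ann. Probab. 16 (1988).

\bibitem{Tu} W.T. Tutte, The dissection of equilateral triangles into equilateral triangles, Proc. Cambridge Philos. Soc. 44 (1948).

\bibitem{Wi} D.B. Wilson, Generating random spanning trees more quickly than the cover time, Proc. 28th ACM STOC (1996).

\end{thebibliography}

\end{document}
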